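# Two-dimensional short-range interacting Fermi gases at zero temperature: the weak-coupling equation of state to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the balanced two-component Fermi gas in two dimensions with a weak short-range attraction. We prove that its ground-state energy and its Contact have asymptotic expansions to all orders in the logarithmic coupling $g$, uniformly down to zero range. Coefficients and remainders grow at most factorially, so that in the zero-range limit the optimally truncated series is accurate up to $e^{-c/|g|}$. The same series describes a class of soft repulsive gases.

## 1 Introduction

Ultracold atoms in strongly anisotropic traps realize two-dimensional (2D) Fermi gases with a tunable interaction [1]. In 2D this interaction is marginal, and observables depend on it through the inverse logarithm $g$ of the gas parameter. On the attractive side the Fermi sea is moreover unstable towards pairing [2], so the validity of an expansion around the free gas is not obvious.

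The energy was computed to order $g^2$ in [3], and to order $g^3$ by Beane, Bertaina, Farrell and Marshall [4]. These are formal expansions without error estimates. Monte Carlo results cover the whole BCS-BEC crossover [5]. In [6] Bertaina fitted a second-order coefficient $0.69(4)$ for the attractive gas, against the perturbative value $0.227$ that describes his repulsive data, and called for an analytical study of this difference. Later, [4] reconciled theory and simulation by including the third order.

On the rigorous side, the first order for repulsive potentials is due to Lieb, Seiringer and Solovej [7]. Hainzl, Saxler and Seiringer recently obtained the second order as an upper bound [8]. For the attractive zero-range gas, Goto proved stability [9]. At fixed ultraviolet cutoff, perturbation theory is known to converge down to exponentially small temperatures [10–12].

In this article we prove that the energy per particle of the attractive gas, in the zero-range limit, satisfies
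$$
\Big|\frac{E}{NE_{FG}}-\sum_{k<\ell}c_kg^k\Big|\le A^\ell\,\ell!\,|g|^\ell\qquad\text{for every }\ell\ge1 .
$$
Here $E_{FG}$ is the energy per particle of the free gas and $A$ is a constant. Near the Fermi surface we use the sector method of [10–12], with a pair of norms modelled on [13]. The new steps are a short-distance analysis uniform in the range, and the passage to zero temperature with factorial bounds.

Section 2 introduces the model and the renormalization group. Section 3 derives the equation of state, and Section 4 the Contact.

## 2 Method

We set $\hbar^2/2m=1$ and consider, on a torus of side $L$,
$$
H=\sum_{s=\uparrow,\downarrow}\int\nabla\psi_s^\dagger\cdot\nabla\psi_s-u\int d^\dagger d,\qquad d=(e^{h^2\nabla^2}\psi_\downarrow)(e^{h^2\nabla^2}\psi_\uparrow).\tag{1}
$$
The length $h$ is the range, and $u>0$ is attractive. At energy $-\mathcal E$ the inverse two-body amplitude is proportional to
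$$
\frac1u-\int_0^\infty \frac{e^{-\tau\mathcal E}\,d\tau}{8\pi(\tau+2h^2)} .
$$
For $h^2\mathcal E\to0$ this tends to $\log(\mathcal E/E_A)/8\pi$, where
$$
\frac{8\pi}{u}=-\log(2h^2E_A)-\gamma,\qquad E_A=\frac{8}{a_{2D}^2e^{2\gamma}} .\tag{2}
$$
Here $\gamma$ is Euler's constant and $a_{2D}$ is the scattering length. The zero-range limit means $h\to0$ at fixed $a_{2D}$, taken after $L\to\infty$. In that limit $E_A$ is the dimer binding energy.

As in [6], we put $\varepsilon_F=k_F^2=2\pi n$, $E_{FG}=\varepsilon_F/2$ and
$$
g=\frac1{\log(E_A/2\varepsilon_F)}=-\frac1{2\log(k_Fa_{2D}e^\gamma/2)} .
$$
The energy density $e=nE/N$ is the $L\to\infty$ limit of the lowest energy per unit area at mean density $n$. It is the Legendre transform of the zero-temperature pressure. Our estimates hold for every limit point as $L\to\infty$ or $h\to0$.

### 2.1 Effective actions

At finite $L$ the interaction is a bounded operator, so the partition function $Z$ at inverse temperature $\beta$ is entire in $u$ and in the chemical potential $\mu$. We write $\mu=1+\nu$. The Taylor series of $Z$ is given by Feynman graphs with propagator
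$$
S=\frac1{D-\nu},\qquad D=-i\omega+k^2-1 .
$$

An action is an even, translation-invariant series $\mathcal U=\sum_m\int K_m\psi^m$ in Grassmann fields at points $y=(\tau,x)$. The constant $K_0$ is counted per unit space-time volume. We define
$$
R_\Gamma\,\mathcal U(\psi)=-\log\int d\mu_\Gamma(\phi)\,e^{-\mathcal U(\psi+\phi)}
$$
as a formal series of connected graphs, so that $R_{\Gamma+\Gamma'}=R_{\Gamma'}R_\Gamma$. The bounds below show that these series converge.

Legs may carry sector labels $\sigma$. For $q=1,3$, the norm $\|K\|_q$ is defined as follows.

- Fix the labels of $q$ legs, and sum over all other labels and all spin and charge indices.
- Integrate $w|K|$ over all positions but one. The weight is $w=(1+\xi\,\mathrm{diam})^2$, where diam is the diameter of the set of positions and $\xi$ is specified below.
- Take the supremum over the fixed legs and their labels.

Let $N_{q,a}=\sum_m a^m\|K_m\|_q$, with $m\ge2$ for $q=1$ and $m\ge4$ for $q=3$.

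Let $\kappa$ be a Gram constant of $\Gamma$: $\Gamma_{\sigma\sigma'}(y-y')$ is a scalar product of two vectors of norm at most $\kappa$. One may take for $\kappa^2$ any bound on $(\beta L^2)^{-1}\sum_{\omega,k}|\hat\Gamma|$ over a sector. Let $\alpha=\sup_\sigma\sum_{\sigma'}\int w|\Gamma_{\sigma\sigma'}|$.

**Lemma 1.** *For $a\ge4\kappa$, the part $R^{(n)}$ of $R_\Gamma\,\mathcal U$ of degree $n$ in $\mathcal U$ obeys*
$$
N_{q,a}(R^{(n)})\le N_{q,2a}(\mathcal U)\,\big[C\alpha\kappa^{-2}N_{1,2a}(\mathcal U)\big]^{n-1},\tag{3}
$$
*where $K_2=0$ is assumed if $q=3$. The constant generated obeys the $q=1$ bound times the number of sectors. If the bracket is small, $R_\Gamma$ is analytic and 2-Lipschitz from $N_{1,2a}$ to $N_{1,a}$.*

*Proof.* We use the fermionic tree formula [14]. It writes the connected expectation of $n$ monomials as a sum over spanning trees. Each term is a product of $n-1$ propagators and an average of determinants, which are bounded by one factor $\kappa$ per remaining contracted leg.

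There are $(n-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. An $m$-leg vertex therefore contributes at most
$$
\sum_d d\binom md\kappa^d(a+\kappa)^{m-d}\le C(2a)^m ,
$$
and each line contributes $\alpha\kappa^{-2}$. Summing along the tree gives the case $q=1$.

For $q=3$, the paths joining the three fixed legs meet at one vertex. Use $\|\cdot\|_3$ there and $\|\cdot\|_1$ at all other vertices. The bounds are multilinear, which gives the last statement. ∎

Note also that the $m$-leg kernel of $R^{(1)}\mathcal U-\mathcal U$ involves only kernels with more than $m$ legs.

In each of the next two subsections $M$ is a large scale ratio, chosen separately. Constants $C_M$ may depend on it, and we drop the subscript once $M$ is fixed.

### 2.2 Short distances

Here there are no sectors and $\xi=1$. Let $0\le f\le 1$ be smooth, with $f=1$ for $\tau\le\frac12$ and $f=0$ for $\tau\ge1$. Let $p_\tau$ be the heat kernel. For $\Lambda=1,M,M^2,\dots$ define
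$$
S_\Lambda=1_{\tau>0}\,f(\Lambda\tau)\,e^{\mu\tau}p_\tau(x),\qquad \mathcal V_\Lambda=R_{S_\Lambda}\Big(-u\int\bar d\,d\Big),
$$
with $S_\Lambda$ extended antiperiodically in time.

We call $(h,u)$, with $h\le1$ and $u$ complex, *$\lambda$-admissible* if
$$
8\pi/|u|>\log(1/h^2)+1/\lambda .\tag{4}
$$
Let $G_\Lambda=(1-\partial_\tau^2/\Lambda^2)^{-1}(1-\nabla^2/\Lambda)^{-1}$, acting on every leg, and put
$$
\|\mathcal V\|_b=|K_0|+\sum_{m\ge2}b^m\|G_1K_m\|_1 .
$$

**Proposition 2.** *Given $b$, there are $B,\lambda_0,\beta_0$ such that the following holds for $\lambda\le\lambda_0$ and $\beta\ge\beta_0$.*

*(a) For $1\le L\le\infty$, $\mathcal V_1$ is analytic in admissible $u$ and in $|\nu|<1$, and $\|\mathcal V_1\|_b\le B\lambda$.*

*(b) For $L=\infty$, two admissible pairs with the same $E_A$ and with $h,h'\le h_*\le1$ satisfy $\|\mathcal V_1-\mathcal V_1'\|_b\le B\lambda(h_*+e^{-\beta})$.*

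*Proof.* We may assume that $b$ is large.

**Graphs.** All lines run forward in time. A graph without directed cycles has a first vertex, and both its incoming legs are external. Removing first vertices one at a time shows that the only such graphs with at most four legs are the ladders, as is familiar from scattering in vacuum [4]. Their sum is $-\int\bar d\,X*d$, with
$$
X=u\sum_{n\ge0}(u\Pi)^{*n},\qquad \Pi=1_{\tau>0}\,f(\Lambda\tau)^2e^{2\mu\tau}p_{\tau+2h^2}(x)^2 .
$$
We have $\int p_t^2=1/8\pi t$, up to $O(1)$ on the torus. For $\mathrm{Re}\,\mu\le8\Lambda$ this gives $8\pi\int w|\Pi|\le\log(1/h^2)+C$. By (4),
$$
\textstyle\int w|X|\le C\lambda\quad\text{uniformly in }h\text{ and }\Lambda .\tag{5}
$$

Every other graph with at most four legs has a directed cycle, which must wind around the time circle. Its integrand depends on $\mu$ through $e^{\mu t}$, where the total duration $t$ of its lines is at least $\beta$.

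Let $Y(u,\mu)$ be a sum of such graphs, analytic in admissible $u$ and bounded in norm by $Y_0$ for $\mathrm{Re}\,\mu\le s$. Then
$$
\|Y\|\le Y_0\,e^{-\beta(s-\mathrm{Re}\,\mu)} .\tag{6}
$$
Indeed, each Taylor coefficient in $u$ of $e^{-\beta\mu}Y$ is bounded in the half-plane. The maximum principle and Cauchy's estimate bound these coefficients summably. Hence $e^{-\beta\mu}Y$ is itself bounded, and the maximum principle applied once more gives (6).

**Induction.** First replace $S_\Lambda$ by $S_\Lambda-S_{\Lambda_{\rm top}}$, which preserves (5) and (6). Starting from $\Lambda_{\rm top}$, we show that
$$
\mathcal N_\Lambda:=\sum_{m\ge2}b^m\Lambda^{m/2-2}\|K_m\|_1\le B\lambda\qquad\text{for }\mathrm{Re}\,\mu\le4\Lambda .
$$
Put $\Lambda'=\Lambda/M$ and let $\mathrm{Re}\,\mu\le8\Lambda'$. The slice $S_{\Lambda'}-S_\Lambda$ is smooth and supported in $1/2\Lambda\le\tau\le M/\Lambda$, so $\alpha\le C_M/\Lambda$. A dyadic piece $\tau\sim t$ contributes $C/t$ to $\kappa^2$, so $\kappa^2=C\Lambda$.

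For small $\lambda$, Lemma 1 bounds the output by $2B\lambda$, with $b/2$ in place of $b$. In the norm $\mathcal N_{\Lambda'}$ its three parts are then bounded as follows.

- The terms with $m\ge6$ gain a factor $2^mM^{2-m/2}\le64/M$.
- The ladder is at most $Cb^4\lambda$, by (5).
- The remaining terms with $m=2,4$ are at most $C_MB\lambda e^{-4\beta\Lambda'}$ on $\mathrm{Re}\,\mu\le4\Lambda'$, by (6).

Choosing $M$, then $B$, then $\lambda_0$ and $\beta_0$, closes the induction. By (6) the constants generated sum to at most $C\lambda e^{-\beta}$.

At fixed $h$ every graph converges in norm as $\Lambda_{\rm top}\to\infty$, because the smeared lines are bounded. Vitali's theorem removes $\Lambda_{\rm top}$. Since $G_1$ costs a constant per leg, (a) follows after enlarging $b$.

**Comparison.** Let $\delta_\Lambda$ be the norm $\mathcal N_\Lambda$ of $G_\Lambda(\mathcal V_\Lambda-\mathcal V'_\Lambda)$. For $|\nu|<1$, the covariance $G_\Lambda^{-1}(S_{\Lambda'}-S_\Lambda)G_\Lambda^{-1}$ has $\kappa$ and $\alpha$ of the same size as before. Moreover $G_\Lambda^{-1}G_{\Lambda'}$ is convolution with a probability measure of bounded second moment. By the Lipschitz bound, the terms with $m\ge6$ contribute at most $(C/M)\delta_\Lambda$ to $\delta_{\Lambda'}$.

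It remains to compare the ladders at a scale $\Lambda\le h_*^{-2}$. The kernel of $G_\Lambda$ has integrable first derivatives, so translating a smoothed leg by $y$ costs $C(\Lambda|\tau|+\Lambda^{1/2}|x|)w$. Dropping the form factors from the external legs therefore costs $C\lambda h_*\Lambda^{1/2}$.

Next, $X-X'=X*\Xi*X'$ with $\Xi=(1/u'-1/u)\delta+\Pi-\Pi'$. Direct integration gives
$$
8\pi\textstyle\int\Pi=-\log(2h^2)+c(\Lambda,\mu)+O(h\Lambda^{1/2}),
$$
with $c(\Lambda,\mu)$ independent of $h$. By (2), $|\int\Xi|\le Ch_*\Lambda^{1/2}$. We also have
$$
\int|\Pi-\Pi'|\,(\Lambda\tau+\Lambda^{1/2}|x|)\,w\le Ch_*\Lambda^{1/2}.
$$
For $\tau\le h_*^2$ this holds for $\Pi$ and $\Pi'$ separately. For $\tau>h_*^2$ the mean value theorem bounds the $x$-integral by $Ch_*^2\tau^{-2}(\Lambda\tau)^{1/2}$.

Thus, for large $M$,
$$
\delta_{\Lambda'}\le\tfrac12M^{-1/2}\delta_\Lambda+C\lambda\big(h_*\Lambda'^{1/2}+e^{-\beta}\big).
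$$
Iterating from $\Lambda\simeq h_*^{-2}$, where $\delta_\Lambda\le C\lambda$, proves (b). ∎

### 2.3 The Fermi surface

The propagator still to be integrated is
$$
S-S_1=\frac{F(D-\nu)}{D-\nu},\qquad F(\zeta)=-\int f'(\tau)e^{-\tau\zeta}d\tau .
$$
The function $F(D-\nu)$ decreases rapidly in $(\omega,k)$, and $F(0)=1$.

**Proposition 3.** *There are $b,c,C$ with the following property. Let $\mathcal V(z,\nu)$ be an action at $L=\infty$, analytic for $z$ in a disc and $|\nu|<1$. Suppose it conserves particle number and is invariant under rotations and spin rotations. Suppose also that $\|\mathcal V\|_b\le\lambda$, with $\beta\ge3$ and $\lambda\log\beta\le c$.*

*Then the construction below gives analytic functions $\nu(z)$ and $P(z)$, whose values at $z$ depend only on $\mathcal V(z,\cdot)$, with*
$$
|\nu(z)|\le C\lambda,\qquad|P(z)-1/4\pi|\le C(\lambda+\beta^{-2}).
$$
*If $\mathcal V=\mathcal V_1$ and $z=u$ is real, then $\nu(u)$ is real and $P(u)$ is the infinite-volume pressure of (1) at $\mu=1+\nu(u)$.*

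*Proof.*

**The steps.** Let $\Lambda_j=M^{-j}$ and $\chi_j=\chi(|D|/\Lambda_j)$, where $\chi$ is smooth, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Put
$$
S^{j}[\Sigma]=\frac{\chi_j}{D+\chi_j\Sigma},\qquad \Sigma_0=-\nu,\qquad\mathcal U_0=\mathcal V,
$$
$$
\Gamma_0=S-S_1-S^{1}[\Sigma_0],\qquad \Gamma_j=S^{j}[\Sigma_j]-S^{j+1}[\Sigma_j]\quad(j\ge1).
$$
Split $R_{\Gamma_j}\mathcal U_j$ into a constant $e_j$, a two-leg kernel $Q_j$, and the part $\mathcal U_{j+1}$ with $m\ge4$. Absorb $Q_j$ into the propagator by setting $\Sigma_{j+1}=\Sigma_j+\hat Q_j$.

Since $|\omega|\ge\pi/\beta$, no field is left after $j_*\le C\log\beta$ steps. Collecting the Gaussian normalizations gives, as a formal series,
$$
\log Z=\log\frac{Z_{\rm free}(1+\nu)}{\prod_{\omega,k}(1-\nu\chi_1/D)^2}+2\sum_{j\ge1}\sum_{\omega,k}\log\frac{D+\chi_j\Sigma_j}{D+\chi_{j+1}\Sigma_j}-\beta L^2\sum_{j\ge0}e_j .\tag{7}
$$
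The $\nu$-derivative of the first term is $-2\beta L^2\,\Gamma_0(y=0)$. We define $P$ as the right side of (7) divided by $\beta L^2$, with momentum sums replaced by integrals.

For $|\nu|<\Lambda_1/2$, $\Gamma_0$ is a Schwartz function. Lemma 1 therefore applies to step 0, with covariance $G_1^{-1}\Gamma_0G_1^{-1}$.

**Sectors.** At scale $j\ge1$ take $\xi=\Lambda_j$. Multiply a smooth angular partition of unity, with arcs of length $\sim\Lambda_j^{1/2}$, by $\chi(|D|/2\Lambda_j)$. This gives functions $\zeta_{j,\sigma}$ whose sum is rotation invariant and equals 1 on the support of $\chi_j$.

In the variables $(\omega/\Lambda_j,\ k_{\rm normal}/\Lambda_j,\ k_{\rm tangent}/\Lambda_j^{1/2})$ the $\zeta_{j,\sigma}$ are uniformly smooth bumps. Their Fourier transforms thus have bounded weighted $L^1$ norms. We multiply each leg of $\mathcal U_j$ by $\zeta_{j,\sigma}$ and define, with a large constant $b_1$,
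$$
n_m=b_1^m\Lambda_j^{3m/4-5/2}\|K_m\|_1,\qquad t_m=b_1^m\Lambda_j^{3m/4-3}\|K_m\|_3 .
$$

We need two counting facts. First, refine a kernel from scale $i$ to scale $j>i$, and let $r=(\Lambda_i/\Lambda_j)^{1/2}$. Each unfixed leg has $Cr$ choices of sector, except the last. Momentum conservation fixes that one up to $Cm$ choices. So $\|K_m\|_q$ grows by at most $C^mr^{m-q-1}$, that is,
$$
n_m\to C^mr^{3-m/2}n_m,\qquad t_m\to C^mr^{2-m/2}t_m .\tag{8}
$$

Second, we claim
$$
n_4\le Ct_4 .\tag{9}
$$
The signed directions of four legs are unit vectors with $|z_1+\dots+z_4|\le C\Lambda_j$. If $|z_1+z_2|\le\Lambda_j^{1/2}$, both $(z_1,z_2)$ and $(z_3,z_4)$ are antipodal up to $C\Lambda_j^{1/2}$. Otherwise the pairs $(z_1,z_2)$ and $(-z_3,-z_4)$ have bisectors that agree up to $C\Lambda_j^{1/2}$. The cosines of their half-angles agree up to $C\Lambda_j$, so the two pairs coincide up to $C\Lambda_j^{1/2}$. In either case one fixed sector leaves at most $C\Lambda_j^{-1/2}$ triples, which proves (9).

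**Self-energy.** Extend $\hat Q_i$ to real $\omega$ by integrating its kernel over $|\tau|\le\beta/2$. The extension is rotation invariant. Let $q_i$ be its value at $\omega=0$, $|k|=1$, and put
$$
s_j=-\nu+\sum_{i<j}q_i .
$$
Suppose $\|Q_i\|_1\le C\lambda\Lambda_i$ for all $i<j$. For any bump $\zeta$ adapted to a sector of scale $j$, we claim
$$
\int w\,\big|[\zeta(\hat Q_i-q_i)]^\vee\big|\le C\lambda\Lambda_j .\tag{10}
$$

On the support of $\zeta$, $\hat Q_i$ equals a sum $\hat K$ of $O(1)$ sector components. For $p\le2$, the $p$-th derivatives of $\hat K$ have Fourier transforms of $L^1$ norm at most $C\lambda\Lambda_i^{1-p}$. The weight $w$ amounts to applying up to two operators $\Lambda_j\partial$. Terms in which at least one of them acts on $\hat K$ are therefore bounded by $C\lambda\Lambda_j$.

In the other terms, rotation invariance allows us to write $\hat K(\omega,k)=\hat K(\omega,|k|\hat e)$, with $\hat e$ the direction of the sector. In the rescaled variables, this function minus $q_i$ has $C^2$ norm at most $C\lambda\Lambda_j$. A function in $H^2(\mathbb R^3)$ has an integrable Fourier transform, so (10) follows.

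If $|s_j|<\epsilon\Lambda_j$, then by (10) $\zeta\Sigma_j$ has weighted norm at most $C(\epsilon+j_*\lambda)\Lambda_j$. Now
$$
\Gamma_j=\frac{\chi_j-\chi_{j+1}}D\,\Big(1+\frac{\chi_j\Sigma_j}D\Big)^{-1}\Big(1+\frac{\chi_{j+1}\Sigma_j}D\Big)^{-1},
$$
and $|D|\ge\Lambda_{j+1}$ on its support. For $\epsilon$ and $j_*\lambda$ small in terms of $M$, the Neumann series converge in weighted $L^1$ in each sector. This gives $\alpha\le C_M/\Lambda_j$. Summing $2/|D|$ over a sector gives $\kappa^2=C\Lambda_j^{3/2}$.

**Induction.** Let $\mathcal N_1=\sum_{m\ge4}n_m$ and $\mathcal N_3=\sum_{m\ge4}t_m$. Fix $b_1$, and then $M$ so large that the factors in (8), times $2^m$, are at most $\frac12$ in one step for $n_m$ with $m\ge8$ and for $t_m$ with $m\ge6$. For $b$ large, step 0 gives $\mathcal N_1,\mathcal N_3\le C_M\lambda$ at $j=1$.

For $n_6$ and $t_4$, write the kernel as its initial value plus the increments of all previous steps. Refine each summand directly to the current scale, which costs one constant by (8). Lemma 1 then gives
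$$
\begin{aligned}
n_{\ge8}(j+1)&\le\tfrac12n_{\ge8}(j)+C_M\mathcal N_1(j)^2,\\
t_{\ge6}(j+1)&\le\tfrac12t_{\ge6}(j)+C_M\mathcal N_1(j)\mathcal N_3(j),\\
n_6(j+1)&\le Cn_6(1)+C_M\sum_{i\le j}\big[n_{\ge8}(i)+\mathcal N_1(i)^2\big],\\
t_4(j+1)&\le Ct_4(1)+C_M\sum_{i\le j}\big[t_{\ge6}(i)+\mathcal N_1(i)\mathcal N_3(i)\big].
\end{aligned}
$$
Suppose $\mathcal N_1,\mathcal N_3\le B_1\lambda$ up to step $j$. These inequalities and (9) bound both norms at step $j+1$ by $C_M\lambda+C_Mj_*B_1^2\lambda^2$. This is at most $B_1\lambda$ if $B_1=2C_M$ and $j_*\lambda$ is small. Lemma 1 also gives
$$
\|Q_j\|_1\le C\lambda\Lambda_j,\qquad |q_j|\le C\lambda\Lambda_j,\qquad |e_j|\le C\lambda\Lambda_j^2 .
$$

To maintain the condition on $s_j$, use it as the independent variable in place of $\nu$. By Rouché's theorem, for $|s_{j+1}|<\epsilon\Lambda_{j+1}$ the equation $s_{j+1}=s_j+q_j(z,s_j)$ has a unique solution with $|s_j|<\epsilon\Lambda_j/2$. This solution is analytic in $(z,s_{j+1})$. For $j=0$ the same argument applies on $|\nu|<\Lambda_1/4$.

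At the end set $s_{j_*}=0$, which defines $\nu(z)$. Then $|s_j|\le C\lambda\Lambda_j$ and $|\nu|\le C\lambda$. The $j$-th logarithmic term in (7) is $O(j\lambda\Lambda_j^2)$ per unit volume. The free pressure at $\mu=1$ is $1/4\pi+O(\beta^{-2})$, so the bound on $P$ follows.

**Identification.** Take $\mathcal V=\mathcal V_1$ and $z=u$, so that $\nu(0)=0$. By uniqueness $\nu$ commutes with complex conjugation, so it is real for real $u$.

Repeat the steps at finite $L$, with the same function $\nu(u)$. Rotation invariance was used only in (10). Each Taylor coefficient in $u$ of $Q_j$ is a finite sum of graphs with bounded, rapidly decaying lines. Its difference from the periodized $L=\infty$ coefficient therefore tends to zero in weighted $L^1$.

The bounds for step $j$ are uniform in large $L$, so the same convergence holds for $Q_j$ itself on any smaller disc. This gives the self-energy bound needed for step $j+1$ at large $L$. There are finitely many steps, so all of them go through.

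Thus (7) defines a bounded analytic function $P_L(u)$, which tends to $P(u)$. The functions $Z(u,1+\nu(u))$ and $e^{\beta L^2P_L(u)}$ have the same Taylor series, so they coincide. ∎

## 3 Energy

**Theorem 4.** *There are real numbers $c_0=1,c_1,c_2,\dots$ and constants $A,\theta,g_0,h_0>0$ such that $|c_k|\le A^kk!$ and the following holds. Let $k_Fh\le h_0$, and let either*
$$
-g_0\le g<0\quad\text{(attractive)}\qquad\text{or}\qquad0<g\log(1/k_Fh)\le g_0\quad\text{(repulsive)}.
$$
*Then for every $\ell\ge1$,*
$$
\Big|\frac E{NE_{FG}}-\sum_{k<\ell}c_kg^k\Big|\le A^\ell\,\ell!\,|g|^\ell+A(k_Fh)^\theta .\tag{11}
$$

In the attractive case $h$ can be sent to zero at fixed $g$. The proof occupies Subsections 3.1 and 3.2.

### 3.1 The zero-temperature limit

Let $J\ge J_0$ be a large integer. Put $\beta=e^J$ and $\lambda=c_*/J$, with $c_*$ a small constant. We parametrize $u$ through (2) by $v=1/\log E_A$.

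For $|v|<\lambda/2$, condition (4) holds in two cases:

- $v$ is negative and $h\le1$ is arbitrary;
- $v$ is complex and $e^{-2J}\le h\le1$.

Take as reference the model with $h=e^{-J}$. Propositions 2 and 3 give functions $\nu_J(v)$ and $P_J(v)$, analytic for $|v|<\lambda/2$.

Now take an admissible model with the same real $v$ and with $h\le e^{-J}$. By Proposition 2(b), the action
$$
\mathcal V_1^{\rm ref}+z(\mathcal V_1-\mathcal V_1^{\rm ref})
$$
has norm at most $2B\lambda$ for $|z|<e^J/2$. Proposition 3 and the Schwarz lemma then give, at $z=1$,
$$
|\nu-\nu_J(v)|+|P-P_J(v)|\le Ce^{-J}.\tag{12}
$$

From now on we choose units with $k_F=1$, and assume
$$
|g|<r_J:=\frac{c_*}{4J},\qquad h\le\frac{e^{-J}}3,\qquad\text{and either }g<0\text{ or }h\ge2e^{-2J}.\tag{13}
$$
Measuring energies in units of $\rho\in[\frac12,8]$ replaces $h$ by $h\sqrt\rho$, and $v$ by
$$
v_\rho=\frac g{1+g\log(2/\rho)} .
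$$
All these rescaled models are admissible.

Let $\mathcal P(\mu,T)$ be the pressure of (1). Apply Propositions 2(a) and 3 with $\rho=8$ and $J=J_0$. This shows that $\mathcal P(\mu,T_1)\le C$ for $\mu\le7$ at the fixed temperature $T_1=8e^{-J_0}$, uniformly in $h$.

The pressure is nonnegative, and it is increasing and convex in each of $\mu$ and $T$. Hence, for $\mu\le6$ and $T\le T_1$,
$$
0\le\mathcal P(\mu,T)-\mathcal P(\mu,0)\le CT ,
$$
and $\mathcal P(\cdot,0)$ is uniformly Lipschitz there. With (12) we obtain, for $\frac12\le\rho\le\frac32$,
$$
\mathcal P\big(\rho[1+\nu_J(v_\rho)],0\big)=\rho^2P_J(v_\rho)+O(e^{-J}).\tag{14}
$$

Define $\tilde P_J(\mu,g)$ by (14) without the error term, allowing complex $g$ and $|\rho-1|<\frac12$. The map from $\rho$ to $\mu$ is the identity up to $O(\lambda)$. So $\tilde P_J$ is analytic for $|\mu-1|<\frac13$ and $|g|<r_J$, and equals $\mu^2/4\pi+O(\lambda)$.

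With $n=1/2\pi$, the function $\mu n-\tilde P_J$ therefore has a unique stationary point near $\mu=1$. Call its value there $\Phi_J(g)/4\pi$. Then $\Phi_J$ is analytic for $|g|<r_J$, real for real $g$, and $|\Phi_J-1|\le C/J$.

For real $g$, the concave function $\mu n-\mathcal P(\mu,0)$ lies within $Ce^{-J}$ of $\mu n-\tilde P_J$ on $[\frac34,\frac54]$. Its maximum is thus attained in this interval. Since $nE_{FG}=1/4\pi$, we conclude that under (13)
$$
\Big|\frac E{NE_{FG}}-\Phi_J(g)\Big|\le Ce^{-J}.\tag{15}
$$

### 3.2 The weak-coupling series

Let $\Psi_j=\Phi_{j+1}-\Phi_j$. It is bounded on the disc $|g|<r_{j+1}$. Applying (15) twice to an attractive model of sufficiently small range gives $|\Psi_j|\le Ce^{-j}$ on the negative radius of this disc.

In the disc slit along that radius, the slit has harmonic measure at least some fixed $\theta\in(0,\frac12]$ at all points with $|g|\le r_{j+1}/2$. The two-constants theorem gives
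$$
|\Psi_j(g)|\le Ce^{-\theta j}\qquad\text{for }|g|\le r_{j+1}/2.\tag{16}
$$
The $k$-th Taylor coefficient of $\Psi_j$ is thus at most $Ce^{-\theta j}(Cj)^k$. We use repeatedly that
$$
\sum_je^{-\theta j}j^k\le C^{k+1}k! .
$$
It follows that the Taylor coefficients of $\Phi_J$ converge to limits $c_k$ with $c_0=1$ and $|c_k|\le A^kk!$.

Given $g$ and $h$, let $J$ be the integer part of
$$
\min\{c_*/(32|g|),\ \log(1/3h)\}.
$$
For small $g_0$ and $h_0$, (13) holds in both cases of the theorem. Write $\Phi_J=\Phi_{J_0}+\sum_{J_0\le j<J}\Psi_j$. The difference $\Phi_J-\sum_{k<\ell}c_kg^k$ then consists of two parts.

1. The Taylor remainders of these terms. By (16) their sum is at most
$$
C\sum_je^{-\theta j}(Cj|g|)^\ell\le C^\ell\ell!\,|g|^\ell .
$$
2. The Taylor polynomials of the $\Psi_j$ with $j\ge J$. Since $\sum_{k<\ell}x^k\le2+\ell(2x)^\ell$ for $x\ge0$, their sum is at most $Ce^{-\theta J}+C^\ell\ell!\,|g|^\ell$.

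Finally, $e^{-\theta J}\le Ch^\theta+Ce^{-c/|g|}$ and $e^{-c/|g|}\le\ell!\,(|g|/c)^\ell$. Together with (15) this proves (11). ∎

### 3.3 Attractive and repulsive regimes

Each Taylor coefficient of $\Phi_J$ is a finite combination of Feynman integrals, with temperature and range of order $e^{-J}$. The $c_k$ are therefore the coefficients of renormalized perturbation theory with both regulators removed. For a circular Fermi surface these are the usual zero-temperature coefficients [15].

The published evaluations give $c_1=2$ and $c_2=3-4\log2$ [3], and $c_3$ is computed in [4]. We have not repeated these calculations, and Theorem 4 does not depend on them.

Choosing $\ell$ as the integer part of $1/(eA|g|)$ in (11) gives, in the zero-range limit,
$$
\Big|\frac E{NE_{FG}}-\sum_{k<\ell}c_kg^k\Big|\le Ce^{-c/|g|}=C\,(k_Fa_{2D}e^\gamma/2)^{-2c}.
$$
Pairing thus contributes to no order in $g$. The BCS condensation energy is proportional to $\varepsilon_Fe^{-1/|g|}$ [2], so we expect that only the constants in this bound can be improved. Mariño and Reis conjectured that the gap causes factorial growth of the perturbative coefficients [16]. Theorem 4 shows that for this gas the growth is no faster than factorial.

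For repulsive models with $k_Fh=e^{-g_0/g}$, the last term of (11) is also exponentially small, and the same coefficients appear. There is therefore no difference between the two signs of $g$ at any order. In particular, the unequal second-order coefficients discussed in [6] cannot be the asymptotic ones for these gases.

## 4 Contact parameter

In our units the Contact [17] is $\mathcal C=\pi\,\partial e/\partial\log a_{2D}$, taken at fixed $n$ and $h$.

**Theorem 5.** *In the attractive case of Theorem 4, after enlarging $A$, both one-sided derivatives satisfy*
$$
\Big|\frac{\mathcal C}{k_F^4}-\frac12\sum_{k<\ell}k\,c_k\,g^{k+1}\Big|\le A^\ell\,\ell!\,|g|^{\ell+1}+A(k_Fh)^\theta\qquad(\ell\ge1).
$$

*Proof.* The energy is concave and nonincreasing in $u$. By (2), $u$ is convex in $t=\log E_A$ when $u>0$. So $e$ is concave in $t$, and its one-sided derivatives lie between its forward and backward difference quotients.

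Choose $J$ as in Subsection 3.2 and use the step $e^{-J/2}$ in $t$, which preserves (13). We have $\partial_t=-g^2\partial_g$, and $\partial_t^2\Phi_J$ is bounded by Cauchy's estimate. Since $\partial/\partial\log a_{2D}=-2\partial_t$, (15) gives
$$
\mathcal C/k_F^4=\tfrac12g^2\Phi_J'(g)+O(e^{-J/2}).
$$
On a smaller disc, (16) gives $|\Psi_j'|\le Cje^{-\theta j}$. The summation of Subsection 3.2, applied to $\Phi_J'$, completes the proof. ∎

With the values quoted above,
$$
\mathcal C/k_F^4=g^2\big[1+(3-4\log2)g+O(g^2)\big]
$$
in the zero-range limit. The corresponding formula in [6] is printed with $3+4\log2$.

## 5 Conclusions

We have proved two-sided expansions to all orders for the energy and the Contact of the weakly attractive 2D Fermi gas. They hold in the thermodynamic limit, at zero temperature and down to zero range. The remainders are factorially bounded, and the energy series also describes soft repulsive gases.

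The proof uses the Gaussian form factor in (1), and does not treat square wells, hard disks or the Upper Branch. We have not evaluated the constants, so we make no claim at the finite couplings of the simulations. Divergence of the series and the precise size of the pairing term remain open.

## References

1. K. Martiyanov, V. Makhalov, A. Turlapov, Phys. Rev. Lett. **105**, 030404 (2010); M. Feld et al., Nature **480**, 75 (2011).
2. K. Miyake, Prog. Theor. Phys. **69**, 1794 (1983); M. Randeria, J.-M. Duan, L.-Y. Shieh, Phys. Rev. Lett. **62**, 981 (1989).
3. P. Bloom, Phys. Rev. B **12**, 125 (1975); J. R. Engelbrecht, M. Randeria, L. Zhang, Phys. Rev. B **45**, 10135 (1992).
4. S. R. Beane, G. Bertaina, R. C. Farrell, W. R. Marshall, arXiv:2212.05177.
5. G. Bertaina, S. Giorgini, Phys. Rev. Lett. **106**, 110403 (2011); H. Shi, S. Chiesa, S. Zhang, arXiv:1504.00925.
6. G. Bertaina, arXiv:1303.3840.
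7. E. H. Lieb, R. Seiringer, J. P. Solovej, Phys. Rev. A **71**, 053605 (2005).
8. C. Hainzl, F. Saxler, R. Seiringer, arXiv:2606.03356.
9. Y. Goto, arXiv:2612.22150.
10. J. Feldman, J. Magnen, V. Rivasseau, E. Trubowitz, Helv. Phys. Acta **65**, 679 (1992).
11. M. Disertori, V. Rivasseau, arXiv:cond-mat/9907130 and cond-mat/9907131.
12. G. Benfatto, A. Giuliani, V. Mastropietro, arXiv:cond-mat/0207210 and cond-mat/0507686.
13. J. Feldman, H. Knörrer, E. Trubowitz, arXiv:math-ph/0209048 and math-ph/0209043.
14. A. Lesniewski, Commun. Math. Phys. **108**, 437 (1987); M. Salmhofer, C. Wieczerkowski, arXiv:math-ph/9909002; A. Giuliani, V. Mastropietro, S. Rychkov, arXiv:2008.04361.
15. W. Kohn, J. M. Luttinger, Phys. Rev. **118**, 41 (1960); J. M. Luttinger, J. C. Ward, Phys. Rev. **118**, 1417 (1960).
16. M. Mariño, T. Reis, arXiv:1905.09569.
17. S. Tan, Ann. Phys. **323**, 2971 (2008); F. Werner, Y. Castin, Phys. Rev. A **86**, 013626 (2012).
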